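\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}

\title[Cubic forms and divisorial contractions]{On the cubic form of a threefold under divisorial contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the cubic form of a terminal threefold determines, up to finite ambiguity, the cubic form of its image under any divisorial contraction. No assumption on the discriminant or on the centre is needed. We also bound the change of $c_1^3$ under the blow-up of a smooth curve, outside two explicit families of cubic forms. Examples show that the first result does not extend to flips, and that the second does not extend to all cubic forms.
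\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to determine how much of a divisorial contraction between complex projective threefolds is controlled by the cup product on the second cohomology group.

The problem goes back to Hirzebruch \cite{Hirzebruch54}, who asked which combinations of Chern numbers of projective manifolds are topological invariants. Kotschick answered this in \cite{Kotschick08,Kotschick12}, and he raised the question of invariance up to finite ambiguity. For a projective threefold, $c_3$ and $c_1c_2$ are bounded by the Betti numbers, so only one Chern number is at stake.

\begin{question}[{\cite[Problem 1]{Kotschick08}}]\label{q}
Is $K_X^3$ bounded as $X$ ranges over the smooth projective threefolds with a given underlying $6$-manifold?
\end{question}

Chern numbers are unbounded on non-K\"ahler complex structures \cite{LeBrun99}, and on projective structures in dimension at least four \cite{ST16}. Question \ref{q} has a positive answer for spin manifolds \cite{ST19} and for smooth Mori fibre spaces \cite{ST20}.

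\medskip

Cascini and Tasin \cite{CT18} proposed to follow both $K^3$ and the cubic form $F(x)=x^3$ on $H^2(-,\Z)$ along the Minimal Model Program (MMP). If $Y\to X$ is the blow-up of a smooth curve in the smooth locus of $X$, with exceptional divisor $E$, then in a suitable integral basis
\begin{equation}\label{e_reduced}
F_Y=ax_0^3+x_0^2\sum_{i=1}^n b_ix_i+G(x_1,\dots,x_n),
\end{equation}
where $a=E^3$ and $G=F_X$. Let $S_Y\in[0,\infty]$ be the supremum of $|a|$ over all expressions \eqref{e_reduced} in which the Hessian determinant of $G$ is not identically zero. Their main result \cite[Theorem 1.3]{CT18} treats contractions to points, and blow-ups as above \emph{under the assumption that the discriminant $\Delta_{F_Y}$ is not zero}. It says that $F_Y$ determines $F_X$ up to finite ambiguity. For blow-ups of curves it also bounds $K_Y^3-K_X^3$ in terms of $b_3(Y)$ and $S_Y$, which is finite under that assumption.

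The assumption on the discriminant is kept in the later work of Schreieder and Tasin on uniruled threefolds \cite{ST20}, and in the programme of Cascini and Chen \cite{CC23}, who bound the change of $K^3$ under flips. It is a serious restriction: it fails for every threefold with a surjective morphism to a curve.

We remove the assumption from the first statement, and we find the cubic forms for which $S_Y$ can be infinite.

\begin{definition}\label{d_exceptional}
A rational cubic form is \emph{exceptional} if, in suitable rational coordinates, it is equal to one of
\begin{align}
&x_0^2x_1+x_1^2x_2+x_2^2x_3+R(x_2,x_4,\dots,x_n),\tag{I}\\
&x_2(x_0^2-dx_1^2)+c(x_0,x_1)+R(x_3,\dots,x_n).\tag{II}
\end{align}
Here $R$ and $c$ are cubic forms, $d$ is a positive integer which is not a square, and $c$ is not divisible by $x_0^2-dx_1^2$.
\end{definition}

An exceptional cubic has a rational singular point at which the Hessian matrix has rank at most two. This is much stronger than the vanishing of the discriminant. Our main result is as follows.

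\begin{theorem}\label{t_main}
Let $Y$ be a terminal $\Q$-factorial projective threefold and let $f\colon Y\to X$ be any divisorial contraction, with exceptional divisor $E$.
\begin{enumerate}
\item The cubic form $F_X$ belongs to a finite set of equivalence classes which depends only on $F_Y$.
\item Assume that $F_Y$ is not exceptional and that $C=f(E)$ is a curve. Then $S_Y$ is finite and $|E^3|$ is bounded in terms of $F_Y$. If $C$ is smooth and contained in the smooth locus of $X$, then
$$|K_Y^3-K_X^3|\le 2S_Y+3b_3(Y)+6<\infty.$$
\end{enumerate}
\end{theorem}

Part (1) and the bound on $E^3$ include contractions to singular curves, which were left open in \cite{CT18}. The list in Definition \ref{d_exceptional} cannot be shortened: every non-degenerate exceptional form admits a lattice on which the coefficient $a$ in \eqref{e_reduced} is unbounded (see Theorem \ref{t_cubic}).

We obtain the following extensions of \cite[Corollaries 1.4 and 1.5]{CT18}.

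\begin{corollary}\label{c_top}
Let $X$ be a terminal $\Q$-factorial projective threefold and let $X\to Y$ be a sequence of steps of the MMP which contains no flips.

Then $F_X$ determines $F_Y$ up to finite ambiguity.
\end{corollary}

\begin{corollary}\label{c_main}
Let $X$ be a smooth projective threefold which is not uniruled, such that $z^2\ne0$ for every non-zero $z\in H^2(X,\Q)$. Assume that a minimal model is reached from $X$ by divisorial contractions to points and to smooth curves in smooth loci.

Then $|K_X^3|$ is bounded in terms of $F_X$ and $b_3(X)$.
\end{corollary}

The main question left by these results is whether Theorem \ref{t_main}(2) and Corollary \ref{c_main} hold for all cubic forms, if the bound is allowed to depend on the whole underlying manifold. We show that they do not.

\begin{theorem}\label{t_example}
There exist a minimal projective threefold $Y$ of general type, with only nodes as singularities, and smooth curves $C_1,C_2,\dots$ in its smooth locus, with the following property. Let $X$ be the blow-up of the nodes of $Y$ and let $X_s$ be the blow-up of $X$ along $C_s$.

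Then the threefolds $X_s$ are simply connected and pairwise diffeomorphic, and $K_{X_s}^3\to-\infty$.
\end{theorem}

Thus the hypothesis on the cubic form in \cite[Theorem 1.3(1) and Corollary 1.5]{CT18} can be weakened but not dropped. In particular, Question \ref{q} has a negative answer even for blow-ups of a fixed minimal threefold along smooth centres.

\medskip

Finally, we consider flips. Cascini and Chen \cite[\S1]{CC23} ask for the analogue of Theorem \ref{t_main}(1), and they prove it when the sublattice pulled back from the base of the flip is also fixed \cite[Theorem 1.3]{CC23}. Some extra information of this kind is necessary.

\begin{proposition}\label{p_flip}
There is a threefold $X$, obtained from a smooth projective threefold by one divisorial contraction, which admits infinitely many flips $X\dashrightarrow X_i^+$ such that the forms $F_{X_i^+}$ are pairwise inequivalent.
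\end{proposition}

Two questions are not decided here. The first is whether $K^3$ is bounded on a $6$-manifold with non-zero discriminant when flips are allowed; the threefold in Proposition \ref{p_flip} has zero discriminant. The second is whether forms of type (II) give counterexamples to Question \ref{q}; the examples in Theorem \ref{t_example} are of type (I).

\section{Preliminary Results}

\subsection{Notation}
Varieties are defined over $\C$, and we use the terminology of \cite{KM98}. A \emph{divisorial contraction} is the contraction of a $K$-negative extremal ray of divisorial type on a terminal $\Q$-factorial projective threefold. A \emph{node} is an ordinary double point. We write $\bar H^2(X,\Z)$ for $H^2(X,\Z)$ modulo torsion. Curves and the Pontryagin class $p_1=c_1^2-2c_2$ are regarded as linear forms on $H^2(X,\Q)$. References to \cite{CT18} follow the arXiv version.

\subsection{Cubic forms}
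A \emph{cubic lattice} is a free abelian group $L$ of finite rank with a symmetric trilinear form on $V=L\otimes\Q$, written as a product. We set $F(x)=x^3$. For $v,w\in V$, the product $v\cdot w$ is an element of $V^*$, and we define
$$q_v(x)=v\cdot x^2=\tfrac13\partial_vF(x).$$
The space $v\cdot V$ is the smallest $U\subseteq V^*$ such that $q_v\in\Sym^2U$. It has dimension $\rk q_v$, and if $q_v\neq 0$ it contains every linear factor of $q_v$. The lattice is \emph{non-degenerate} if some $q_v$ has maximal rank. In this case $v\mapsto q_v$ is injective.

\begin{definition}
A \emph{reduced pair} of $L$ is a pair $(e,\ell)\in L\times L^*$ such that $\ell(e)=1$, the form $q_e$ vanishes on $\ell^\perp$, and the cubic lattice $L_\ell=L\cap\ell^\perp$ is non-degenerate.
\end{definition}

This is \eqref{e_reduced} without coordinates: $a=e^3$, and $G$ is the form on $L_\ell$.

The next lemma is known (cf. \cite[Proposition 3.3]{CT18} and \cite[Theorem 3.5]{BCT25}).

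\begin{lemma}\label{l_rankone}
If $L$ is non-degenerate, there are at most $\dim V$ points $[v]\in\PP(V)$ such that $v^3\ne0$ and $\rk q_v=1$.
\end{lemma}
\begin{proof}
Let $[v]\ne[v']$ be two such points, with $q_v=a\ell^2$ and $q_{v'}=a'\ell'^2$. Then $\ell$ and $\ell'$ are not proportional, and $v\cdot v'=a\ell(v')\ell=a'\ell'(v)\ell'$. Hence $\ell(v')=0$, while $\ell(v)\ne0$. So these points are linearly independent.
\end{proof}

A sequence in a finite dimensional $\Q$-vector space has \emph{bounded denominators} if it lies in a lattice. We often use the following fact: if two sequences of rational numbers have bounded denominators and their product is a non-zero constant, then they take finitely many values.

\begin{lemma}\label{l_denominators}
Let $\phi_i\colon V'\to V$ and $\psi_i\colon V\to V'$ be sequences of linear maps with bounded denominators such that $\psi_i\phi_i=1$.

Then there are only finitely many lattices $\phi_i^{-1}(L)$. In particular, if $F\circ\phi_i$ does not depend on $i$, the cubic lattices $L\cap\phi_i(V')$ fall into finitely many isomorphism classes.
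\end{lemma}
\begin{proof}
Fix a lattice $L'\subseteq V'$. For some $N$ independent of $i$, we have $NL'\subseteq\phi_i^{-1}(L)\subseteq\psi_i(L)\subseteq N^{-1}L'$.
\end{proof}

We need three classical finiteness results. See \cite[Chapter 8]{Lang83} for the first two and \cite[Theorem 4.3]{PR94} for the third.

\begin{theorem}\label{t_arithmetic}
\leavevmode
\begin{enumerate}
\item \textup{(Thue)} An integral binary cubic form with distinct roots represents a non-zero integer in finitely many ways.
\item \textup{(Siegel)} If an irreducible affine curve has infinitely many integral points, then its normalisation has genus zero and at most two points at infinity.
\item \textup{(Borel)} If $\mathbf G\subseteq\GL_n$ is an algebraic group over $\Q$, then $\mathbf G(\Z)$ has finitely many conjugacy classes of finite subgroups.
\end{enumerate}
\end{theorem}

\subsection{Cubic forms on threefolds}
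If $X$ is a terminal $\Q$-factorial projective threefold, then $\bar H^2(X,\Z)$ is a non-degenerate cubic lattice \cite[Lemma 2.11]{CT18}.

\begin{lemma}\label{l_saturated}
Let $f\colon Y\to X$ be a divisorial contraction and let $\xi$ be a contracted curve. Then $f^*\bar H^2(X,\Z)=\bar H^2(Y,\Z)\cap\xi^\perp$.
\end{lemma}
\begin{proof}
By \cite[Lemma 2.16]{CT18} and its proof, $b_2(Y)=b_2(X)+1$ and $R^1f_*\Z=0$. So the equality holds over $\Q$. By the Leray spectral sequence, an integral class comes from $X$ if it vanishes on every fibre. It remains to see that $H^2(f^{-1}(x),\Z)$ is torsion free for all $x$. This is clear for fibres of dimension at most one, and it is \cite[Lemma 4.6]{CT18} if the fibre is the exceptional divisor.
\end{proof}

Let $Y\to X$ be the blow-up of a smooth curve $C$ of genus $g$ in the smooth locus of $X$, and let $a=E^3=K_X\cdot C+2-2g$. Then $H^k(Y,\Z)=H^k(X,\Z)\oplus H^{k-2}(C,\Z)$, and for $x\in H^2(X,\Q)$ we have
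\begin{equation}\label{e_blowup}
\begin{aligned}
F_Y(x+uE)&=F_X(x)-3u^2\,C\cdot x+au^3,\\
p_1(Y)\cdot(x+uE)&=p_1(X)\cdot x-3\,C\cdot x+au,\\
K_Y^3-K_X^3&=-2a+6-6g.
\end{aligned}
\end{equation}
See \cite[Proposition 14]{OV95} and \cite[Proposition 4.8]{CT18}. We use the second formula only when $X$ is smooth.

\subsection{Topology of threefolds}
By a theorem of Sullivan (\cite[Theorem 12.5]{Sullivan77}, see also \cite{KT91}), the integral cohomology ring and the rational Pontryagin classes determine the diffeomorphism type of a simply connected compact K\"ahler manifold of dimension at least three up to finite ambiguity. We use it in the following form.

\begin{lemma}\label{l_sullivan}
Simply connected smooth projective threefolds with given integral cohomology groups and given triple $(\bar H^2(X,\Z),F_X,p_1(X))$ fall into finitely many diffeomorphism types.
\end{lemma}
\begin{proof}
By Poincar\'e duality, $F_X$ and $b_3$ determine the cohomology ring modulo torsion. Two products on the same group which agree modulo torsion differ by a bilinear map to a finite group. So there are finitely many possible rings, and Sullivan's theorem applies.
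\end{proof}

We also need a standard consequence of the Hodge index theorem.

\begin{lemma}\label{l_vertical}
Let $X$ be a smooth projective threefold fibred over a curve with connected fibres, and let $\sum m_i\Phi_i$ be a fibre. Assume that $x\in H^2(X,\Q)$ vanishes on a general fibre $\Phi$.

Then there is a rational combination $\Delta$ of the $\Phi_i$ such that $x-\Delta$ pulls back to zero on a resolution of each $\Phi_i$.
\end{lemma}
\begin{proof}
Let $A$ be ample. By Zariski's lemma, the kernel of the matrix $(\Phi_i\cdot\Phi_j\cdot A)$ is spanned by $(m_i)$. Since $\sum m_i\,x\cdot\Phi_i\cdot A=0$, there is $\Delta$ such that $(x-\Delta)\cdot\Phi_i\cdot A=0$ for all $i$. Write $x-\Delta=\alpha+\beta+\bar\beta$, with $\alpha$ real of type $(1,1)$ and $\beta$ of type $(2,0)$. Then $\alpha^2\cdot\Phi_i\le0$ and $\beta\cdot\bar\beta\cdot\Phi_i\ge0$, with equality only if the class vanishes on a resolution of $\Phi_i$. Since $\alpha$ and $\beta$ vanish on $\Phi\equiv\sum m_i\Phi_i$, equality holds for all $i$.
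\end{proof}

\section{Cubic forms with infinitely many reduced pairs}

This section is devoted to the following result.

\begin{theorem}\label{t_cubic}
Let $L$ be a non-degenerate cubic lattice, and let $(e,\ell)$ range over its reduced pairs.
\begin{enumerate}
\item The cubic lattices $L_\ell$ fall into finitely many isomorphism classes.
\item If $F$ is not exceptional, then $e^3$ takes finitely many values.
\item If $F$ is exceptional, then $e^3$ is unbounded on the reduced pairs of some lattice in $V$.
\end{enumerate}
\end{theorem}

The plan of studying the locus $\rk q_v\le2$, reducing to binary and ternary forms, and applying Siegel's theorem comes from \cite[\S3]{CT18}. A form of type (II) appears in \cite[Example 3.17]{CT18}. We describe this locus in a different way, starting from the remark that the planes $v\cdot V$ attached to the points of an irreducible family meet each other. This leaves three cases. Each of them can contain infinitely many reduced pairs, so we construct isomorphisms between the lattices $L_\ell$.

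\subsection{Families of points of rank two}
Call an infinite sequence of reduced pairs $(e_i,\ell_i)$ \emph{generic} if
\begin{itemize}
\item $e_i^3\ne0$ and $\rk q_{e_i}=2$ for all $i$, and
\item the points $[e_i]\in\PP(V_\C)$ are distinct, and every infinite subset of them has the same Zariski closure $\mathcal C$.
\end{itemize}
Then $\mathcal C$ is irreducible of positive dimension. We fix a generic sequence until \S\ref{s_general}. Let $W\subseteq V$ be the span of the $e_i$, let $U=W\cdot V\subseteq V^*$ be the span of the products, and set
$$W_0=W\cap U^\perp=\{w\in W\mid w\cdot W=0\},\qquad U_0=U\cap W^\perp,$$
$$r=\dim W/W_0=\dim U/U_0.$$
These objects do not change when we pass to a subsequence. Note that $\ell_i\in U$, that $q_w\in\Sym^2U$ for $w\in W$, and that $q_w\in\Sym^2U_0$ for $w\in W_0$.

\begin{lemma}\label{l_dichotomy}
Either $r=1$, or $\dim U\le3$ and $e_i\cdot W=e_i\cdot V$ for all but finitely many $i$.
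\end{lemma}
\begin{proof}
Assume first that $W\cdot W$ is spanned by one form $m$, and write $w\cdot w'=\beta(w,w')m$. Then $m(e_1)\ne0$, as $e_1^3\ne0$. If $w,w'\in W$ and $m(w)=0$, then
$$\beta(w,w')m(e_1)=w\cdot w'\cdot e_1=\beta(w',e_1)m(w)=0.$$
Hence $W\cap m^\perp\subseteq W_0$ and $r=1$.

Assume now that $\dim W\cdot W\ge2$. We work over $\C$, and let $v,v'$ represent points of $\mathcal C$ of rank two. For a general pair $v\cdot v'\ne0$, because $e_1^2\ne0$. This product lies in both $v\cdot V$ and $v'\cdot V$. Since meeting is a closed condition, any two of the lines $\PP(v\cdot V)$ meet. So these lines are coplanar or concurrent.

The lines span $\PP(U)$. If $\dim U\ge4$, they pass through a point $[m]$, and two general ones are distinct. Then $v\cdot v'\in\C m$ for all pairs, a contradiction.

Similarly, if $v\cdot W\ne v\cdot V$ for all $v$, then $v\cdot W=\C v^2$ for general $v$. Thus $0\ne v\cdot v'\in\C v^2\cap\C v'^2$ for a general pair. So $\C v^2$ is constant and $\dim W\cdot W=1$, again a contradiction. Therefore $v\cdot W=v\cdot V$ on a dense open subset of $\mathcal C$.
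\end{proof}

\begin{proposition}\label{p_one}
If $r=1$, then along a subsequence $e_i^3$ is constant and the lattices $L_{\ell_i}$ are isomorphic.
\end{proposition}
\begin{proof}
As $\ell_i$ vanishes on $W_0$ and $\ell_i(e_i)=1$, the vector $e_i$ generates $(L\cap W)/(L\cap W_0)\cong\Z$. So we may assume that $e_i-e_1\in W_0$ for all $i$. Then $a=e_i^3$ and $m=e_i^2/a$ do not depend on $i$. Put $u_i=\ell_i-m\in U_0$.

Write $q_{e_i}=\ell_in_i$. Then $n_i(e_i)=a$ and $2am=2e_i^2=n_i+a\ell_i$. Hence
$$q_{e_i}=a(m^2-u_i^2).$$
The map $x\mapsto x-u_i(x)e_i$ is an isomorphism $m^\perp\to\ell_i^\perp$, and
\begin{equation}\label{e_one}
F(x-u_i(x)e_i)=F(x)+2a\,u_i(x)^3\qquad\text{for }x\in m^\perp.
\end{equation}

Regard $N=\sum\zeta_k\otimes w_k\in U_0\otimes W_0$ as an endomorphism of $V$. Then $N^2=0$ and $m\circ N=u_i\circ N=0$. Since $W_0\cdot W_0=0$, we have
$$F(x+Nx)=F(x)+\delta(N)(x),\qquad\text{where }\delta(N)=3\sum\zeta_kq_{w_k}.$$
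We claim that, along a subsequence, $u_i^3$ is constant modulo the image of $\delta$.

We may assume that the Zariski closure of the $u_i$ in $U_0\otimes\C$ is irreducible. On this closure $u^2$ is constant modulo $\mathcal Q=\{q_w\mid w\in W_0\otimes\C\}$, because $a(u_1^2-u_i^2)=q_{e_i-e_1}$. If $\dot u$ is a tangent vector at a smooth point $u$, then $u\dot u\in\mathcal Q$, so $3u^2\dot u$ lies in the image of $\delta\otimes\C$. Thus $u\mapsto u^3$ has zero differential modulo this image, and the claim follows.

Using a linear section of $\delta$ over its image, we find $N_i$ with bounded denominators such that $\delta(N_i)=2a(u_1^3-u_i^3)$. Define $\phi_i\colon m^\perp\to\ell_i^\perp$ by
$$\phi_i(x)=x+N_ix-u_i(x)e_i.$$
By \eqref{e_one}, $F\circ\phi_i=F+2au_1^3$. A left inverse of $\phi_i$ is $v\mapsto(1-N_i)(v-m(v)e_i)$. We conclude by Lemma \ref{l_denominators}.
\end{proof}

\subsection{The binary and ternary cases}

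\begin{proposition}\label{p_two}
If $r=2$, then $F$ is of type \textup{(I)}, and along a subsequence the lattices $L_{\ell_i}$ are isomorphic.
\end{proposition}
\begin{proof}
By Lemma \ref{l_dichotomy}, $\dim U_0\le1$, and we may assume that $e_i\cdot W=e_i\cdot V$ for all $i$. Hence $U=W\cdot W$, and $q_{e_i}|_W$ has rank two. So the binary cubic $f$ induced by $F$ on $W/W_0$ is not a multiple of a cube.

\medskip

\textbf{Step 1.} We show that $f$ has a double root, at which almost all the $\ell_i$ vanish.

Let $\bar L$ be the image of $L\cap W$ in $W/W_0$. It has a basis $\bar e_i,h_i$ with $\ell_i(h_i)=0$, and $\bar e_i\cdot h_i^2=0$. Each point $[\bar e_i]$ occurs only finitely often, since every subsequence of the $e_i$ spans $W$. In this basis $f=a_ix^3+3b_ix^2z+c_iz^3$, and the discriminant $-27c_i(a_i^2c_i+4b_i^3)$ does not depend on $i$.

If the discriminant is not zero, then $c_i=f(h_i)$ takes finitely many values, all non-zero. By Thue's theorem there are finitely many $h_i$. But $h_i$ determines $[\bar e_i]$, a contradiction.

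Thus $f=x_0^2x_1$ in rational coordinates. Write $\bar e_i=(\epsilon_0,\epsilon_1)$ and $h_i=(\eta_0,\eta_1)$. If $\eta_0\ne0$, the equation $\bar e_i\cdot h_i^2=0$ reads $2\epsilon_0\eta_1+\epsilon_1\eta_0=0$. The determinant $\epsilon_0\eta_1-\epsilon_1\eta_0$ is non-zero and constant up to sign, so the same holds for $\epsilon_0\eta_1$ and $\epsilon_1\eta_0$. This leaves finitely many $\bar e_i$. Hence we may assume that $\eta_0=0$ for all $i$.

\medskip

\textbf{Step 2.} We put $F$ in normal form.

Lift $x_0,x_1$ to $U$, and lift the dual basis to $v_0,v_1\in W$. Then $\ell_i(v_1)=0$. If $U_0=0$, then $\ell_i$ is proportional to $x_0$ and $3q_{v_1}=x_0^2$. So $L_{\ell_i}$ is degenerate, which is excluded.

Hence $U_0$ is spanned by a non-zero form $x_2$. Complete $x_0,x_1,x_2$ to a system of coordinates by forms vanishing on $v_0$ and $v_1$. Since $q_{v_0},q_{v_1}\in\Sym^2U$, we have
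$$F=x_0^2x_1+x_2\,g(x_0,x_1)+x_2^2\,l(x_0,x_1)+R_1(x_2,\dots,x_n).$$
After adding multiples of $x_2$ to $x_0$ and $x_1$, we may assume that $g=\gamma x_1^2$. If $\gamma=0$, then $W\cdot W$ is spanned by $x_0$ and $x_1$, which contradicts $U=W\cdot W$. So we may rescale $x_2$ to get $\gamma=1$.

For $v=\alpha v_0+\beta v_1$, the ternary form
$$3q_v=\beta x_0^2+2\alpha x_0x_1+2\beta x_1x_2+l(\alpha,\beta)x_2^2$$
has determinant $-\beta^3-\alpha^2l(\alpha,\beta)$. This vanishes at only finitely many points $[v]$, so $W_0\ne0$. It follows that there is $v_3\in W_0$ with $3q_{v_3}=x_2^2$. The forms $x_0,x_1,x_2$ vanish on $v_3$, so we may take $v_3$ as the basis vector dual to $x_3$. Then $R_1=x_2^2x_3+R(x_2,x_4,\dots,x_n)$. Taking $x_3+l$ as a new coordinate, we obtain (I).

\medskip

\textbf{Step 3.} We have $\ell_i=t_i(x_0+s_ix_2)$, with $t_ix_0(e_i)=1$. Hence $t_i$ takes finitely many values and $s_i$ has bounded denominators. The map
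$$\phi_i(x_1,\dots,x_n)=(-s_ix_2,\ x_1,\ x_2,\ x_3-s_i^2x_1,\ x_4,\dots,x_n)$$
is an isomorphism onto $\ell_i^\perp$, and it has a left inverse which is polynomial in $s_i$. Since $F\circ\phi_i=x_1^2x_2+x_2^2x_3+R$, Lemma \ref{l_denominators} applies.
\end{proof}

\begin{proposition}\label{p_three}
If $r=3$, then $F$ is of type \textup{(II)}, and along a subsequence the lattices $L_{\ell_i}$ are isomorphic.
\end{proposition}
\begin{proof}
By Lemma \ref{l_dichotomy}, $U_0=0$, and so $W_0=0$. Thus $V=W\oplus U^\perp$ and $W\cdot U^\perp=0$. So $F=f+R$, where $f$ is a non-degenerate ternary cubic on $W$ and $R$ is a cubic on $U^\perp$. The lattice $L_{\ell_i}$ contains $(L_{\ell_i}\cap W)\oplus(L\cap U^\perp)$ with bounded index. Hence we may assume that $V=W$.

The curve $\mathcal C$ is a component of the Hessian curve of $f$, and it is not a line. The projections $\pi_i=\ell_i\otimes e_i$ are distinct integral endomorphisms of $L$. As $\ell_i$ is one of the two factors of $q_{e_i}$, we may assume that they lie on an irreducible affine curve which dominates $\mathcal C$. By Siegel's theorem, $\mathcal C$ is rational.

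The Hessian of a smooth plane cubic is a smooth cubic or a triangle. The Hessians of a cuspidal cubic, of a conic with a tangent line, and of a triangle are unions of lines. So $f$ defines either an irreducible nodal cubic or a conic with a secant line. Over $\C$ we may write
$$f=u^3+\mu v^3+3uvz,\qquad\mu\in\{0,1\}.$$
The Hessian curve is $u^3+\mu v^3=uvz$, and $\mathcal C$ is parametrised birationally by $e(t)=(t^2,t,t^3+\mu)$. We have
$$q_{e(t)}=(u+tv)(t^2u+\mu v+tz).$$
If $\mu=1$, the second factor takes the value $2t(t^3+1)$ at $e(t)$. The corresponding curve of projections has at least four points at infinity, so this factor occurs for only finitely many $i$. If $\mu=0$, the symmetry $v\leftrightarrow z$ exchanges the two families of factors. In both cases we may assume that $\ell_i$ is proportional to $u+t_iv$, with distinct $t_i$.

The singular point $[0,0,1]$ is the common zero of the $\ell_i$, so it is represented by a primitive vector $Z\in L$. The form $Q=q_Z$ descends to a non-degenerate form on $L/\Z Z$. Choose a basis $h_i,Z$ of $L_{\ell_i}$. Since $e_i\cdot h_i\cdot Z=0$, the vectors $e_i,h_i$ give an orthogonal basis of $L/\Z Z$. Hence $Q(e_i)Q(h_i)=\det Q$, and we may assume that $Q(h_i)=k\ne0$ is constant. We have
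$$f(xh_i+zZ)=h_i^3x^3+3kx^2z.$$
Adding an integral multiple of $Z$ to $h_i$, we may assume that $|h_i^3|\le3|k|$. So there are finitely many classes of lattices $L_{\ell_i}$.

Finally, $Q$ represents $k$ infinitely often, so it is indefinite and has no non-trivial rational zero. Thus $f=x_2(x_0^2-dx_1^2)+c(x_0,x_1)$ over $\Q$, with $d$ a positive non-square. The form $x_0^2-dx_1^2$ does not divide $c$, because $f$ does not define a triangle.
\end{proof}

\subsection{Proof of Theorem \ref{t_cubic}}\label{s_general}

\begin{proof}
For (1) and (2), take an infinite sequence of distinct reduced pairs. It is enough to find a subsequence along which the $L_{\ell_i}$ are isomorphic and, unless $F$ is exceptional, $e_i^3$ is constant.

Assume first that $e_i^3=0$ for infinitely many $i$. For these, $F(x+te_i)=F(x)+3t^2e_i^2\cdot x$ for $x\in\ell_i^\perp$. So the reflection $x\mapsto x-2\ell_i(x)e_i$ is an automorphism of $(L,F)$, with fixed lattice $L_{\ell_i}$. By Borel's theorem, infinitely many of these reflections are conjugate under automorphisms of $(L,F)$. Their fixed lattices are then isomorphic.

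So we may assume that $e_i^3\ne0$ for all $i$. A point $[e]$ comes from at most four reduced pairs, since $e$ is primitive, $\ell$ divides $q_e$ and $\ell(e)=1$. By Lemma \ref{l_rankone}, we may assume that the $[e_i]$ are distinct and that $\rk q_{e_i}=2$. A subsequence with minimal Zariski closure is generic. It has $r\le3$ by Lemma \ref{l_dichotomy}, and we conclude by Propositions \ref{p_one}, \ref{p_two} and \ref{p_three}.

\medskip

We now prove (3). In type (I), take the standard lattice, an integer $s$, and
$$e=(1,s,0,-s^3,0,\dots,0),\qquad\ell=x_0+sx_2.$$
Then $3q_e=\ell\cdot(sx_0+2x_1-s^2x_2)$ and $e^3=s$. The form on $\ell^\perp$ is equivalent to $x_1^2x_2+x_2^2x_3+R$. Both this form and $F$ are non-degenerate exactly when $\det(\partial_j\partial_kR)_{j,k\ge4}\ne0$. So $(e,\ell)$ is a reduced pair.

In type (II), put $u,v=x_0\pm\sqrt d\,x_1$. Then $F=\lambda u^3+\bar\lambda v^3+3uvz+R$, where $z$ is a rational linear form, $0\ne\lambda\in\Q(\sqrt d)$, and the bar is Galois conjugation. Let $\epsilon\in\Z[\sqrt d]$ be a unit of norm one and put $\tau=\lambda\epsilon^3+\bar\lambda\bar\epsilon^3$. Let $e$ be the point with $(u,v,z)=(\epsilon,\bar\epsilon,\tau)$ and $x_3=\dots=x_n=0$, and let $\ell=\frac12(\bar\epsilon u+\epsilon v)$. Then
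$$q_e=2\ell\cdot(\lambda\epsilon^2u+\bar\lambda\bar\epsilon^2v+z),\qquad e^3=4\tau.$$
The form on $\ell^\perp$ is the direct sum of $R$ and a non-degenerate binary form. For a suitable $N$, all these pairs are reduced pairs of the lattice on which $x_0,x_1,Nz,x_3,\dots,x_n$ are integral. As $\tau$ is unbounded, (3) follows.
\end{proof}

\section{Proof of the main results}

\subsection{Divisorial contractions}

\begin{proof}[Proof of Theorem \ref{t_main}]
Let $L=\bar H^2(Y,\Z)$. By Lemma \ref{l_saturated}, $\bar H^2(X,\Z)=L\cap\xi^\perp$ for a contracted curve $\xi$. If $f(E)$ is a point, then $E^3\ne0$ and $q_E$ is a multiple of $\xi^2$. By Lemma \ref{l_rankone}, there are at most $b_2(Y)$ possibilities for $\xi^\perp$.

Assume that $f(E)$ is a curve $C$. As terminal threefold singularities are isolated, $f$ is the blow-up of $C$ over a general point of $C$. So a general fibre $\xi$ of $E\to C$ satisfies $E\cdot\xi=-1$. Moreover $q_E$ vanishes on $\xi^\perp$, since $H^4(C,\Q)=0$.

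The class of $E$ need not lie in $L$. However, $E$ is an integral cycle, so its class lies in
$$L^\sharp=\{v\in V\mid v\cdot L\cdot L\subseteq\Z\}.$$
This is a lattice containing $L$, because $v\mapsto q_v$ is injective. Thus $L'=L+\Z E$ is one of finitely many lattices determined by $F_Y$, and $(E,-\xi)$ is a reduced pair of $L'$. The index of $L\cap\xi^\perp$ in $L'\cap\xi^\perp$ is at most $[L^\sharp:L]$. So (1) follows from Theorem \ref{t_cubic}(1).

Theorem \ref{t_cubic}(2), applied to $L$ and to the lattices $L'$, shows that $S_Y<\infty$ and bounds $E^3$. If $C$ is smooth of genus $g$ and lies in the smooth locus, then $|E^3|\le S_Y$ and $2g\le b_3(Y)$. The last inequality of (2) follows from \eqref{e_blowup}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c_top}]
There are fewer than $b_2(X)$ steps. We apply Theorem \ref{t_main}(1) to each of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c_main}]
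Let $X=X_0\to\dots\to X_k$ be the given sequence. If a class $z$ on $X_{i+1}$ satisfies $z^2=0$ as a linear form, then so does its pull-back to $X_i$, because its square also vanishes on the exceptional divisor. Hence no $F_{X_i}$ has a rational singular point, and none is exceptional.

By Corollary \ref{c_top} and Theorem \ref{t_main}(2), the numbers $E^3$ for the contractions to curves are bounded in terms of $F_X$. If $X_i\to X_{i+1}$ has centre a curve $C$, then $H^1(C,\Q)$ is a summand of $IH^3(X_i,\Q)$, and hence of $H^3(X,\Q)$, by the decomposition theorem. So $2g(C)\le b_3(X)$, and \eqref{e_blowup} bounds the change of $K^3$.

A contraction to a point changes $K^3$ by an amount bounded in terms of $b_2(X)$ \cite[Proposition 4.4]{CT18}. Finally, $0\le K_{X_k}^3\le6b_2(X)+36b_3(X)$ by \cite[Theorem 1.2]{CT18}.
\end{proof}

\subsection{Diffeomorphic blow-ups}
In the next criterion, the classes $Z$ and $D$ make the cubic form of the blow-up a form of type (I). The class $G$ is used to correct the Pontryagin class.

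\begin{proposition}\label{p_criterion}
Let $X$ be a simply connected smooth projective threefold, let $V=H^2(X,\Q)$ and let $p=p_1(X)$. Assume that there are $Z,D,G\in V$ and $y,b,c\in V^*$, with $y\ne0$, such that
\begin{enumerate}
\item $q_Z=y^2$, $q_D=2yb$ and $q_G=2yc$;
\item $y(Z)=y(D)=y(G)=0$, $D\cdot G=0$ and $b(D)=-1$;
\item $p(Z)=p(D)=0$ and $p(G)\ne0$.
\end{enumerate}

Then the blow-ups of $X$ along smooth connected curves of a fixed genus, with class in $b+\Q y$, fall into finitely many diffeomorphism types.
\end{proposition}
\begin{proof}
From (1) and (2) we get
$$Z^2=Z\cdot D=Z\cdot G=0,\qquad D^2=-y,\qquad G^2=c(G)y,$$
and $b(Z)=c(Z)=b(G)=0$.

Let $X_C$ be the blow-up along a curve $C$ of class $b+dy$, and let $\alpha=E^3/3$. As $C$ varies, $d$ and $\alpha$ have bounded denominators. Write the elements of $\tilde V=V\oplus\Q E$ as $x+uE$, and put $\lambda=b+dy-\alpha u$. By \eqref{e_blowup},
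$$F_{X_C}=F_X-3u^2\lambda,\qquad p_1(X_C)=p-3\lambda.$$
We compare these with the fixed forms $F_*=F_X-3u^2b$ and $p_*=p-3b$ on $\tilde V$. Set
$$\mu=\alpha u-(d+\alpha^2)y,\qquad\rho=3\alpha^2/p(G),$$
$$g_0(x+uE)=x'+(u+\alpha y)E,\qquad\text{where }x'=x+\mu D+\rho yG.$$
Then $y(x')=y$, $b(x')=\lambda+\alpha^2y$ and $p(x')=p+3\alpha^2y$. Hence $p_*\circ g_0=p_1(X_C)$.

Modulo $y^2$, we have
\begin{align*}
F_X(x')&\equiv F_X+6\mu yb-3\mu^2y\equiv F_X+6\alpha uyb-3\alpha^2u^2y,\\
-3(u+\alpha y)^2\,b(x')&\equiv-3u^2\lambda-6\alpha uyb+3\alpha^2u^2y.
\end{align*}
Thus $F_*\circ g_0=F_{X_C}-3y^2\zeta$, where $\zeta$ is a linear combination of $u,y,b,c$ whose coefficients are fixed polynomials in $\alpha$ and $d$. In particular $\zeta(Z)=0$. The map $g=g_0+\zeta Z$ then satisfies
$$F_*\circ g=F_{X_C},\qquad p_*\circ g=p_1(X_C).$$

The map $g-1$ sends each term of the filtration
$$\tilde V\supseteq y^\perp\supseteq y^\perp\cap u^\perp\supseteq\Q Z\supseteq0$$
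into the next one. So $g$ is unipotent, and both $g$ and $g^{-1}$ have bounded denominators. By Lemma \ref{l_denominators}, there are finitely many lattices $g(\bar H^2(X,\Z)\oplus\Z E)$. Hence the triples $(\bar H^2(X_C,\Z),F_{X_C},p_1(X_C))$ fall into finitely many isomorphism classes. The cohomology groups of $X_C$ depend only on the genus of $C$, and we conclude by Lemma \ref{l_sullivan}.
\end{proof}

\subsection{Proof of Theorem \ref{t_example}}
We take for $Z$ the fibre of a morphism to $\PP^1$. The conditions on $Z$ then say that the general fibre has signature zero, and that $H^2(X,\Q)$ has one-dimensional image in its cohomology. We use free quotients of products of two curves, with a monodromy which exchanges the factors. The classes $D$ and $G$ are components of two singular fibres. The construction borrows two classical devices: Galois closures of general covers, as in \cite{Miyaoka83}, and small resolutions of fibre products of surfaces, as in \cite{Schoen88}.

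\begin{proof}[Proof of Theorem \ref{t_example}] There are six steps.

\medskip

\textbf{Step 1.} \emph{A fibred surface with an action of $\mathfrak S_4$.}
Let $S\to\PP^1$ be a ruling of $\PP^1\times\PP^1$, blown up at one point of the fibre over $3$. Denote its fibres by $S_u$, so that $S_3=S'\cup S''$. Let $\mathcal L$ be a sufficiently ample line bundle on $S$, of degree $m$ on the fibres. Choose
$$P=z^4+a_1z^3+a_2z^2+a_3z+a_4,\qquad a_k\in H^0(S,\mathcal L^k),$$
general subject to the conditions
$$P|_{S_1}=(z-s_0)P_3,\qquad P|_{S_2}=(z-s_1)(z-s_2)(z^2-s_3^2s_4).$$
Here $s_0,\dots,s_4$ are general binary forms of degrees $m,m,m,m-1,2$, and $P_3$ is a general monic cubic with coefficients of degrees $m,2m,3m$. Let
$$\Sigma=\Big\{(z_1,\dots,z_4)\in\mathcal L^{\oplus4}\ \Big|\ \prod(z-z_i)=P\Big\}.$$
This is a finite flat $\mathfrak S_4$-cover of $S$. Let $\phi\colon\Sigma\to\PP^1$ be the induced map, with fibres $\Sigma_u$. All the fibres are reduced, since the discriminant of $P$ does not vanish on any component of a fibre of $S$.

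At each point of $S_1$, $S_2$, $S_3$ or of a general fibre, $P$ has at least three distinct roots. So $\mathfrak A_4$ acts freely on the corresponding fibres of $\Sigma$. Along these fibres, $\Sigma\to S$ is locally either \'etale or the double cover branched along the discriminant. The restriction of the discriminant has simple zeros on a general fibre. On $S_3$ it has simple zeros, away from $S'\cap S''$. On $S_1$ and $S_2$ it has zeros of order at most two. Therefore $\Sigma_1,\Sigma_2,\Sigma_3$ are nodal curves, and:
\begin{itemize}
\item $\Sigma_1$ is the union of the four smooth irreducible curves $B_i=\{z_i=s_0\}$, any two of which meet in the same number $\nu>0$ of points;
\item $\Sigma_2$ has twelve components, which are rational and are permuted transitively by $\mathfrak A_4$;
\item $\Sigma_3=B'\cup B''$, where $B'$ and $B''$ are the preimages of $S'$ and $S''$; they are smooth and irreducible, and they meet in $24$ points.
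\end{itemize}
For irreducibility we use that a connected simply branched cover of $\PP^1$ has full symmetric monodromy.

The surface $\Sigma$ is smooth outside $\Sigma_1\cup\Sigma_2$ by Bertini's theorem. It is smooth at the nodes of $\Sigma_1$ and $\Sigma_2$, because for general $P$ the discriminant has non-zero derivative there in the direction transverse to the fibre. By adjunction, $K_\Sigma$ is the pull-back of $K_S+6\mathcal L$, so it is ample.

\medskip

\textbf{Step 2.} \emph{The topology of $\Sigma$.}
We use the following Lefschetz theorem \cite[Part II, \S1.1]{GM88}. Let $M\subseteq\PP^N$ be a smooth connected quasi-projective variety of dimension $n$, and let $H$ be a linear subspace of codimension $k$. If $H_\delta$ is a small neighbourhood of $H$, then $\pi_j(M\cap H_\delta)\to\pi_j(M)$ is bijective for $j<n-k$ and surjective for $j=n-k$.

The total space $M$ of $\mathcal L^{\oplus4}$ is the complement of the vertex $\PP^3$ in a projective cone over $S$. The surface $\Sigma$ is cut out by four hypersurfaces which have no common point on the vertex. After a Veronese embedding, $\Sigma=M\cap H$ as a set, with $k=4$, and $M\cap H_\delta$ retracts onto $\Sigma$. Hence $\Sigma$ is simply connected and $H_2(\Sigma,\Z)\to H_2(S,\Z)$ is surjective.

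We may assume that $\Sigma_\infty$ is a general fibre, and we set $\Sigma^\circ=\Sigma\setminus\Sigma_\infty$. Fix a general $u$. Call a loop in $\Sigma_u$ \emph{vanishing} if it becomes trivial in a singular fibre after transport along some path. Since the fibres are reduced, van Kampen's theorem shows that $\pi_1(\Sigma^\circ)$ is the quotient of $\pi_1(\Sigma_u)$ by the vanishing loops.

A meridian of $\Sigma_\infty$ commutes with the image of $\pi_1(\Sigma_u)$, and it normally generates $\pi_1(\Sigma^\circ)$. So this group is cyclic. It is then the cokernel of the map $H_2(\Sigma,\Z)\to\Z$ given by intersection with $\Sigma_\infty$. This cokernel is trivial, as $S\to\PP^1$ has a section. We conclude that \emph{the vanishing loops normally generate $\pi_1(\Sigma_u)$}.

\medskip

\textbf{Step 3.} \emph{The threefolds $Y$ and $X$.}
Let $\mathcal B\subseteq\C$ be the finite set of $u$ such that $\Sigma_u$ is singular or $\mathfrak A_4$ does not act freely on it. Let $\psi$ be a general polynomial of degree five such that
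$$\psi(1)=\psi(-1)=1,\qquad\psi(2)=2,\qquad\psi(-2)=3.$$
By a dimension count, $\psi$ is unramified over $\mathcal B$, and $\psi(t)$ and $\psi(-t)$ both lie in $\mathcal B$ only for $t=\pm1,\pm2$. Let $\Sigma^\pm$ be the base change of $\Sigma$ by $\psi(\pm t)$. These surfaces are smooth. Set
$$T=\Sigma^+\times_{\PP^1}\Sigma^-=\{(p,q,t)\mid\phi(p)=\psi(t),\ \phi(q)=\psi(-t)\}\subseteq\Sigma\times\Sigma\times\PP^1.$$
The singular points of $T$ lie over $t=\pm1,\pm2$, at the pairs of nodes of the two curves. They are nodes $\xi_1\xi_2=\eta_1\eta_2$, at which the fibre consists of the four planes $\xi_j=\eta_k=0$. The canonical bundle of $T$ is the restriction of $K_\Sigma\boxtimes K_\Sigma\boxtimes\mathcal O(18)$, so it is ample.

The fibres of $T\to\PP^1$ are reduced, so $\pi_1(T)$ is generated by the fundamental groups of the two factors of a general fibre. Since paths lift along $\psi$, all vanishing loops in either factor are trivial in $T$. By Step 2, $T$ is simply connected.

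Let $\sigma\in\mathfrak S_4$ act on $T$ by
$$(p,q,t)\mapsto\begin{cases}(\sigma p,\sigma q,t)&\text{if $\sigma$ is even,}\\(\sigma q,\sigma p,-t)&\text{if $\sigma$ is odd.}\end{cases}$$
The group $\mathfrak A_4$ acts freely, so each non-trivial stabiliser is generated by a transposition $\tau$. The fixed locus of $\tau$ consists of the two smooth curves $q=\tau p$ over $t=0,\infty$. Thus $Y_0=T/\mathfrak S_4$ has nodes and smooth curves of transversal $A_1$ singularities, and $K_{Y_0}$ is ample. Since $\mathfrak S_4$ is generated by elements with fixed points, $Y_0$ is simply connected \cite{Armstrong68}.

The function $t^2$ defines a fibration $Y_0\to\PP^1$. Its fibres over $1$ and $4$ are
$$(\Sigma_1\times\Sigma_1)/\mathfrak A_4\qquad\text{and}\qquad(\Sigma_2\times\Sigma_3)/\mathfrak A_4.$$
Each of them has exactly two components. For the first fibre, this is because $\mathfrak A_4$ is $2$-transitive on the $B_i$; let $G_0$ be the image of $\bigcup_iB_i\times B_i$. For the second fibre, let $D_0$ be the image of $\Sigma_2\times B'$. It is a Cartier divisor.

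At a node lying on it, $G_0$ is either one plane $\xi_1=\eta_1=0$, or the union of this plane with $\xi_2=\eta_2=0$. In both cases, blowing up $G_0$ gives the small resolution in which these two planes contain the exceptional curve.

Let $Y$ be the blow-up of $Y_0$ along $G_0$ and along the $A_1$ curves. Then $Y$ has only nodes and $Y\to Y_0$ is crepant, so $K_Y$ is nef and big. Let $X$ be the blow-up of the nodes of $Y$. Its exceptional divisors are smooth quadrics. It is simply connected, since resolving log terminal threefold singularities preserves the fundamental group \cite[Theorem 7.8]{Kollar93}.

On $X$, let $Z$ be the class of a fibre, $G$ the strict transform of $G_0$, and $D$ the pull-back of $D_0$. The components of the fibre over $1$ span the same space as $Z$, $G$ and the quadrics in that fibre. The same holds over $4$, with $D$ in place of $G$. Both $G$ and $D$ have zero product with $Z$, with every quadric, and with each other.

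\medskip

\textbf{Step 4.} \emph{The class $Z$.}
Fix a general $t$ and let $\Gamma_\pm=\Sigma_{\psi(\pm t)}$. Let $x\in H^2(X,\Q)$. Its pull-back to $\Gamma_+\times\Gamma_-$ is invariant under monodromy in $t$. We claim that its component $\theta$ in $H^1(\Gamma_+)\otimes H^1(\Gamma_-)$ is zero.

The image of $\theta\colon H^1(\Gamma_-)^*\to H^1(\Gamma_+)$ is stable under monodromy in $t$. As $\psi$ is totally ramified over $\infty\notin\mathcal B$, the loops in the $t$-line surject onto $\pi_1(\PP^1\setminus\mathcal B)$. So this image defines a local subsystem of $R^1\phi_*\Q$ on $\PP^1\setminus\mathcal B$. Every $u\in\mathcal B$ is of the form $\psi(t')$ with $\psi(-t')\notin\mathcal B$. Around $t'$ the monodromy of $\Gamma_-$ is trivial, so the subsystem has trivial monodromy around $u$. Hence it is constant. It is then zero, because $b_1(\Sigma)=0$. This proves the claim.

Odd permutations exchange the two factors. So $x$ has the same degree $y(x)$ on $\Gamma_+\times\{q\}$ and on $\{p\}\times\Gamma_-$. Therefore $y^\perp$ is the kernel of the restriction to a general fibre $(\Gamma_+\times\Gamma_-)/\mathfrak A_4$, and $q_Z=y^2/6$. This fibre has signature zero and trivial normal bundle, so $p_1(X)\cdot Z=0$.

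By Lemma \ref{l_vertical}, when we intersect classes in $y^\perp$ with cycles in a fibre, we may replace them by divisors supported in that fibre. Now $H^2(X,\Q)$ is spanned by $y^\perp$ and the pull-back of $K_Y$. It follows that every class has the same degree on the two rulings of each quadric. Hence $X\to Y$ is a composition of divisorial contractions to points, and $Y$ is $\Q$-factorial. So $Y$ is a minimal threefold of general type.

\medskip

\textbf{Step 5.} \emph{The class $G$.}
We compute on the \'etale $\mathfrak A_4$-cover of a neighbourhood of the fibre over $1$. There $G$ pulls back to $\tilde G=G_1+\dots+G_4$, where $G_i$ is the blow-up of $B_i\times B_i$ at the $9\nu^2$ pairs of nodes of $\Sigma_1$ lying on it.

Let $\Theta$ be the total transform on $G_i$ of the $3\nu$ horizontal and the $3\nu$ vertical curves through these points. Let $\Lambda$ be the sum of the exceptional curves. The other components of the fibre cut out on $G_i$ the divisor $(\Theta-2\Lambda)+\Lambda$. The components $G_j$ with $j\ne i$ cut out the sum $\Lambda'$ of the $3\nu^2$ exceptional curves over $\bigcup_{j\ne i}(B_i\cap B_j)^2$. Thus
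$$G_i|_{G_i}\equiv-\Theta+\Lambda,\qquad\tilde G|_{G_i}\equiv-\Theta+\Lambda+\Lambda'.$$
We have $\Theta^2=18\nu^2$, and $G_i$ has signature $-9\nu^2$. Hence
\begin{align*}
\tilde G^2\cdot G_i&=18\nu^2-6\nu^2-4\cdot3\nu^2=0,\\
p_1\cdot G_i&=3\operatorname{sign}(G_i)+G_i^3=-27\nu^2+9\nu^2.
\end{align*}
So $G^3=0$ and $p_1(X)\cdot G=-6\nu^2\ne0$. By Lemma \ref{l_vertical} and the end of Step 3, $q_G$ vanishes on $y^\perp$. Thus it is divisible by $y$.

\medskip

\textbf{Step 6.} \emph{The class $D$ and the curves $C_s$.}
On the \'etale cover, $D$ is the pull-back of the curve $B'\subseteq\Sigma^-$ over $t=2$, which has self-intersection $-24$. So $D^3=0$ and $D^2\ne0$. As in Step 5, $q_D$ is divisible by $y$.

Let $\tilde T$ be the blow-up of the nodes of $T$, with projections $\pr_\pm$ to $\Sigma^\pm$. The normal bundle of $T$ in $\Sigma^+\times\Sigma^-$ comes from $\PP^1$. So on the smooth locus of $T$ we have $p_1=\pr_+^*p_1(\Sigma^+)+\pr_-^*p_1(\Sigma^-)$. If $A\subseteq\Sigma^-$ is a general very ample curve, its preimage lies in this locus, and
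$$p_1(\tilde T)\cdot\pr_-^*A=3\operatorname{sign}(\Sigma^+)\deg(A\to\PP^1).$$
By linearity, the same formula holds for $B'$, which has degree zero over $\PP^1$. Hence $p_1(X)\cdot D=0$.

Let $\Gamma$ be a component of $\Sigma_2$. For each $s\ge1$, choose a morphism $S'\to\Gamma$ of degree $s$ which sends $S'\cap S''$ to a smooth point of $\Sigma_2$. Let $\chi_s\colon B'\to S'\to\Gamma$ be the composition. The graph $\{(\chi_s(q),q,2)\mid q\in B'\}$ avoids the nodes of $T$. It is disjoint from its translates, because $\chi_s$ is $\mathfrak A_4$-invariant and $\mathfrak A_4$ acts freely on $\Sigma_2$. So its image is a smooth curve $C_s\cong B'$ in the smooth locus of $Y$, and
$$D\cdot C_s=-24,\qquad K_X\cdot C_s=24s\,K_\Sigma\cdot\Gamma+K_\Sigma\cdot B'.$$
In particular, $K_{X_s}^3\to-\infty$ by \eqref{e_blowup}.

Now replace $D$ by $D/24$. Rescale $y$ so that $D^2=-y$, and rescale $Z$ so that $q_Z=y^2$. Then $q_D=2yb$ with $b(D)=-1$, and $D\cdot x=b(x)y$ for all $x\in y^\perp$. The forms $b$ and $C_s$ agree on $D$, and both vanish on $Z$ and on the quadrics. By Lemma \ref{l_vertical} they agree on $y^\perp$, so $C_s\in b+\Q y$.

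All the hypotheses of Proposition \ref{p_criterion} hold. After passing to a subsequence, the threefolds $X_s$ are pairwise diffeomorphic.
\end{proof}

\subsection{Flips}

\begin{proof}[Proof of Proposition \ref{p_flip}]
Let $S$ be the blow-up of $\PP^2$ at nine very general points, and let $h$ be the class of a line. Applying Cremona transformations to the pencil of lines through one of the points, we obtain conic bundles $S\to\PP^1$ whose fibre classes $\gamma$ have unbounded degree $d=h\cdot\gamma$.

Let $T$ be the blow-up of $S\times\PP^1$ along a general line in $S\times\{\infty\}$. Let $E'$ be its exceptional divisor, and let $Z$ be the class of $S\times\{0\}$. Blow up a very general point $o\in T$, and then a very general line in the exceptional plane $P$. On the resulting smooth threefold $X_0$, the plane $P$ has normal bundle $\mathcal O(-2)$. Let $X_0\to X$ be its contraction. Then $X\to T$ is a weighted blow-up with weights $(1,1,2)$, and its exceptional divisor $E$ has $E^3=\frac12$.

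Each $\gamma$ defines a morphism $T\to\PP^1\times\PP^1$. Let $C$ be the strict transform of its fibre through $o$. On $X_0$, this curve has normal bundle $\mathcal O(-1)^{\oplus2}$ and meets $P$ transversally in one point. On $X$, we have $E\cdot C=\frac12$ and $K_X\cdot C=-\frac12$. The cone of curves of $X$ over $\PP^1\times\PP^1$ is polyhedral. If $A$ is ample on $T$, then $A-2(A\cdot C)E$ is zero on $C$ and positive on all other curves in fibres. So $C$ spans a flipping ray.

Its flip $X^+$ is Francia's flip. It is smooth, and it is obtained by flopping $C$ in $X_0$ and then contracting the transform $\mathbb F_1$ of $P$ along its ruling. A class $v$ on $X$ with $v\cdot C=k$ has a transform on $X^+$ which pulls back to $v+kP$. The cube of this class is $v^3+4k^3$ before the flop, and the flop subtracts $(2k)^3$. Write the elements of $L=H^2(X^+,\Z)$ as $x+zZ+wE'+uE$, with $x\in H^2(S,\Z)$, and put $g=\gamma\cdot x$. Then $k=g+u/2$, and
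$$F_{X^+}=3zx^2-3w^2(h\cdot x)-w^3+\tfrac12u^3-\tfrac12(u+2g)^3.$$

A real singular point of this cubic satisfies
$$x^2=0,\qquad2zx=w^2h+(u+2g)^2\gamma,\qquad g(u+g)=0.$$
Squaring the second equation gives $w=0$. Multiplying it by $x$ then gives $g(u+2g)^2=0$, so $g=0$. By the Hodge index theorem, $x=t\gamma$ for some $t$. The real singular points therefore form the conic $2zt=u^2$, which spans $\Pi=\langle\gamma,Z,E\rangle$.

It follows that the index in $L^*$ of the subgroup generated by $(\Pi\cap L)\cdot L$ is an invariant of $F_{X^+}$. We have
$$q_Z=x^2,\qquad q_\gamma=2zg-dw^2,\qquad q_E=-2g(u+g).$$
So the index is finite, and every element of the subgroup takes on $E'$ a value divisible by $d$. Hence the index is at least $d$. As $d$ is unbounded, we obtain infinitely many inequivalent cubic forms.
\end{proof}

\end{document}
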